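\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,mathtools,a4wide,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bGa}{\boldsymbol{\Gamma}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\Rss}{\mathscr{R}_\rho^{\mathrm{ss}}}
\newcommand{\Sinf}{S_\infty}
\newcommand{\GFS}{\Gamma_{F,S}}
\newcommand{\GFv}{\Gamma_{F_v}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
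\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pat}{Pat}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A canonical action of the derived deformation ring]{A canonical action of the derived Galois deformation ring in characteristic 0}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

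\begin{abstract}
We study Venkatesh's conjecture for a cohomological cusp form $\Pi$ on $\GL_n$ over a CM field $F$, assuming that its $p$-adic Galois representation $\rho$ stays irreducible over $F(\zeta_{p^\infty})$. We construct a canonical free action of the potentially semistable derived deformation ring of $\rho$ on the $\Pi$-part of homology, and characterise it by a reciprocity law. The construction applies to every prime $p$ when $[F^+:\Q]>n$, and otherwise to every $p$ below more than one place of $F^+$. Nothing is assumed about the reduction of $\rho$ or about the local components of $\Pi$. The key step is a degree-shifting argument which needs no auxiliary $p$-adic place and leaves no nilpotent ideal.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In the Langlands programme, spaces of automorphic forms are expected to be governed by the geometry of moduli spaces of Galois representations. Venkatesh and his collaborators \cite{Ven,GV,PV} used this idea to explain why one cusp form appears in many degrees of the cohomology of an arithmetic group: the moduli space is derived, and its higher homotopy should move classes between degrees.

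Let $F$ be an imaginary CM field, put $f=[F^+:\Q]$, and let $n\geq2$. We consider a regular algebraic cuspidal representation $\Pi$ of $\GL_n(\mathbb{A}_F)$ of weight $\lambda$. After fixing a prime $p$ and an isomorphism $\Qp\cong\mathbb{C}$, we have the Galois representation
\[
\rho\colon\Gamma_F\to\GL_n(E)
\]
of \cite{HLTT,Sch}, where $E/\Q_p$ is finite. The $\Pi$-part $H_*(X_K,V_\lambda)_\Pi$ of the homology of the locally symmetric space of level $K$ lives in degrees $[q_0,q_0+l_0]$, where $q_0=fn(n-1)/2$ and $l_0=fn-1$. Let
\[
V_\Pi=H^1_f(F,\ad\rho(1))
\]
be the dual adjoint Bloch--Kato Selmer group. The $p$-adic form of the prediction in \cite{PV} is the following.

\begin{conjecture}
The space $V_\Pi$ has dimension $l_0$, and $\bigwedge V_\Pi$ acts naturally and freely on $H_*(X_K,V_\lambda)_\Pi$.
\end{conjecture}

The exterior algebra should be the homotopy ring of the potentially semistable derived deformation ring $\Rss$. Galatius--Venkatesh \cite{GV} constructed such an action in the Fontaine--Laffaille setting, conditionally on conjectures about torsion classes. Molin \cite[\S4]{Mol} recently obtained an isomorphism $\pi_*(\Rss)\cong\bigwedge V_\Pi$ and a free action in arbitrary weight and level, under seven assumptions:
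\begin{enumerate}
\item $p\nmid 2n$;
\item $\Pi$ is tempered almost everywhere;
\item $\zeta_p\notin F$, and $\bar\rho$ has enormous image over $F(\zeta_{p^\infty})$;
\item $\bar\rho$ is absolutely irreducible and decomposed generic;
\item $p$ splits in an imaginary quadratic subfield of $F$;
\item the $p$-adic places of $F^+$ satisfy a degree inequality taken from \cite{Hev};
\item the Weil--Deligne representations of $\rho$ are generic.
\end{enumerate}
His action depends a priori on the choices made in a Taylor--Wiles argument, and he expects it to be canonical.

We remove all seven assumptions in favour of an irreducibility condition in characteristic~0, and we construct an action which involves no choices. For the latter we need the following condition.
\begin{quote}
\textbf{(H)} We have $f\geq2$, and at least one of the following holds: (a) $f>n$; (b) $F^+$ has more than one place above $p$; (c) for some embedding $\iota$ of $F$, the entries of $\lambda_\iota$ are distinct.
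\end{quote}
Condition (b) holds whenever the torsion local-global compatibility theorem of \cite{Hev} applies.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
Suppose that $\rho|_{\Gamma_{F(\zeta_{p^\infty})}}$ is absolutely irreducible.
\begin{enumerate}
\item We have $\dim V_\Pi=l_0$ and a canonical isomorphism $\pi_*(\Rss)\cong\bigwedge V_\Pi$.
\item If \textup{(H)} holds, there is a canonical free action of $\pi_*(\Rss)$ on $H_*(X_K,V_\lambda)_\Pi$. It is determined by its anticommutators with the derived Hecke operators, and every choice of Taylor--Wiles primes and of an ultrafilter produces this same action.
\end{enumerate}
\end{theorem}

Part (1) already gives the \emph{existence} of a free action for every $F$, by counting dimensions. The main content of the theorem is part (2). Its hypothesis can often be read off from $\Pi$.

\begin{corollary}\label{cor:intro}
Suppose that $n=2$ or that $\Pi$ has a supercuspidal component, and that $\Pi$ is not isomorphic to a twist of itself by a non-trivial character of finite order. If $f>n$, both conclusions of Theorem \ref{thm:intro} hold for every prime $p$.
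\end{corollary}

Part (1) amounts to the vanishing of the adjoint Selmer group together with assumption (7). The closest earlier result is that of A'Campo--Hevesi--Thorne--Whitmore \cite{AHTWb}, following \cite{AC}. They prove the vanishing without residual hypotheses, but assume (7) and that $\rho$ has enormous image over $F(\zeta_{p^\infty})$. Our irreducibility hypothesis is the one used by Thorne \cite{Tho} in the polarisable case. The reciprocity law in part (2) is modelled on the one obtained by Venkatesh \cite{Ven} under strong residual and local assumptions; see also \cite[\S15]{GV}.

Let us explain the proof. Patching gives a complex $C$ over $\Sinf=E[[y_1,\dots,y_r]]$, and the derived Hecke operators are the linear terms of its differential. The local-global compatibility theorems of \cite{ACC,CN,Hev,AHTWa} control the Hecke algebra of $C$ at best modulo a nilpotent ideal. They therefore cannot distinguish $[\Sinf\xrightarrow{y_1}\Sinf]$ from $[\Sinf\xrightarrow{y_1^2}\Sinf]$, where all derived Hecke operators vanish. They also require $F^+$ to have several $p$-adic places. This cannot be arranged by base change, since we want an action on the homology over $F$ itself.

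We deal with both problems by a variant of the degree-shifting argument of \cite{ACC}. A character modulo $p^N$ can have Hodge--Tate weights which no Hecke character has, provided that it may ramify at auxiliary primes. We twist by such a character and adjoin an auxiliary cusp form on $\mathrm{U}(n,n)$. This moves the classes of interest into the middle degree of the boundary of $\mathrm{U}(2n,2n)$, where the quantitative vanishing theorem of \cite{AHTWa} lifts them to characteristic~0. We treat only a certain quotient of the cohomology, and in general only one degree in $n$, but there we lose no nilpotent ideal. This suffices to prove that $C$ is a direct sum of Koszul complexes. Global duality then identifies its equations with $V_\Pi$; this use of ramified classes goes back to Wiles, see \cite{KP}.

To remove assumption (7), we observe that the patched Hecke algebra has embedding codimension at most $l_0$. Following Harris \cite{Har}, we tensor $\rho$ with a representation of dimension $k$ induced from a character. Then $l_0$ grows linearly in $k$, whereas a non-generic place would force the embedding codimension to grow quadratically.

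\subsection*{Outline}
Section \ref{sec:prelim} collects the results which we take from the literature. Section \ref{sec:shift} contains the degree-shifting argument, and Section \ref{sec:WD} a local estimate for moduli of Weil--Deligne representations. In Section \ref{sec:main} we patch and prove the main theorem.

\subsection*{Notation and conventions}
We write $\Gamma=\Gamma_F$ and $F_\infty=F(\zeta_{p^\infty})$. Complex conjugation is $c$, and a place of $F$ is \emph{split} if it is split over $F^+$. The field $E$ has ring of integers $\O$ and is enlarged freely; it contains the eigenvalues of all elements of $\rho(\Gamma)$. Frobenius elements are geometric and correspond to uniformisers $\varpi_v$, and $q_v$ is the order of the residue field $k(v)$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$, and $\rec^T$ is the Tate normalisation of the local Langlands correspondence. A Weil--Deligne representation $W$ is \emph{generic} if $\Hom(W,W(1))=0$. If $P$ is a monic polynomial, then $P^{[b]}$ and $P^\vee$ are obtained by multiplying its roots by $b$ and by inverting them.

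\section{Preliminaries}\label{sec:prelim}

\subsection{Locally symmetric spaces}
We use the spaces $X_K$ of \cite[\S2.1]{ACC}, for good (in particular neat) subgroups $K$. They have dimension $fn^2-1$, and $\partial X_K$ denotes the Borel--Serre boundary. We identify a $K$-module with its local system. Let $V_\lambda$ be the algebraic representation of highest weight $\lambda$, and let $V_\lambda^\circ$ be a stable lattice which is a tensor product over the embeddings of $F$.

By Franke's theorem, strong multiplicity one and the computation of $(\mathfrak g,K)$-cohomology (see \cite[Thm.~2.4.10]{ACC} and its proof), the generalised eigenspace of $\Pi$ is
\begin{equation}\label{eq:coh}
H^*(X_K,V_\lambda\otimes\sigma)_\Pi=(\Pi^\infty\otimes\sigma)^K\otimes\mathscr{H}^*,\qquad \dim\mathscr{H}^{q_0+i}=\binom{l_0}{i}.
\end{equation}
Here $\sigma$ is any finite-dimensional smooth $E$-representation of $K$, for instance one of the types used in \cite{Mol}, and $\mathscr H^*$ does not depend on $K$ or $\sigma$. We write $H_*(X_K,V_\lambda\otimes\sigma)_\Pi$ for the dual space.

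\begin{theorem}[{\cite{Var}, \cite[Thm.~1.2.1]{AHTWa}}]\label{thm:lgc0}
The representation $\rho$ is de Rham above $p$, with $\iota$-Hodge--Tate weights $\lambda_{\iota,i}+n-i$. For every finite place $v$, we have $\WD(\rho|_{\GFv})^{\mathrm{ss}}\cong\rec^T(\Pi_v)^{\mathrm{ss}}$.
\end{theorem}

Suppose that the level at $u$ is maximal or Iwahori. We let $P_u(X)$ be the polynomial over the centre of the local Hecke algebra which acts on each irreducible $\pi$ as the characteristic polynomial of Frobenius on $\rec^T(\pi)$. The sum of its roots is $T_u$. If $u\mid p$, Hecke operators preserve lattices only after multiplication by a power of $p$. We always multiply the finitely many operators in use, and the maps which are to intertwine them, by a large enough power. This power depends only on the weights and the level at $p$, and we suppress it.

Now let $v\nmid p$, and let $\p$ be the standard parahoric subgroup of type $(m,n-m)$. Given a quotient $\Delta_v$ of $k(v)^\times$ of $p$-power order, let $\p_1$ be the kernel of the map $\p\to\Delta_v$ defined by the determinant of the first block. The corresponding Hecke algebra of the Levi subgroup is commutative. It embeds over $\O$ in the Hecke algebra of $\p_1$, compatibly with the isomorphism from $\pi^{\p_1}$ to the invariants in the Jacquet module; see \cite{BK} and \cite[\S3]{Tho}. It is generated by the diamond operators $\Delta_v$, the coefficients of two monic polynomials $P'_v,P''_v$ of degrees $m,n-m$, and the inverses of their constant terms. We normalise these so that $P_v'P_v''$ acts as the characteristic polynomial of a Frobenius lift $\phi_v$ corresponding to $\varpi_v$. For $\gamma$ in the inertia group $I_v$, let $\langle\gamma\rangle\in\Delta_v$ be its image under class field theory. Put
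\[
\Res_v=\prod_{s=-1}^{1}\Res\big(P'_v,(P_v'')^{[q_v^s]}\big).
\]

\begin{lemma}\label{lem:parahoric}
Let $\pi$ be an irreducible smooth $\Qp$-representation of $\GL_n(F_v)$. The operators above act semisimply on $\Res_v^{n!}\pi^{\p_1}$, and $\Res_v$ is invertible there. Fix an eigenvector in this space. On any representation $s$ of $\GFv$ with $\WD(s)^{F\text{-}\mathrm{ss}}\cong\rec^T(\pi)$, we then have
\begin{equation}\label{eq:TWrel}
(\gamma-1)P_v'(\phi_v)=0,\qquad(\gamma-\langle\gamma\rangle)P''_v(\phi_v)=0\qquad(\gamma\in I_v).
\end{equation}
\end{lemma}
\begin{proof}
We have $\dim\pi^{\p_1}\leq n!$. A system of eigenvalues comes from a subquotient $(\pi'\otimes\eta\circ\det)\boxtimes\pi''$ of the Jacquet module, with $\pi',\pi''$ unramified and $\eta$ extending a character of $\Delta_v$. If $\Res_v\neq0$, the cuspidal supports of the two factors are disjoint, also after twisting one of them by $|\cdot|^{\pm1}$. By \cite{Zel} and the geometric lemma, $\pi$ is then irreducibly induced from this subquotient, and no other subquotient has the same cuspidal support in the Levi subgroup. Hence the generalised eigenspace is a line. Moreover $s=s'\oplus s''$, where inertia acts by $\langle\gamma\rangle$ and $1$, and $\phi_v$ has characteristic polynomials $P_v'$ and $P_v''$.
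\end{proof}

The next lemma replaces the non-Eisenstein condition.

\begin{lemma}\label{lem:boundary}
There is an integer $a=a(n,F)$ with the following property. Let $W$ be a finite $\O$-module with a smooth action of $K$, let $g_1,\dots,g_{n^2}\in\Gamma$, and let $\Gamma'\subset\Gamma$ be open and normal. Then there are places $u_{ij}$, outside any given finite set, such that $\Frob_{u_{ij}}\in g_ig_j\Gamma'$ and $\det(T_{u_{ij}})^a$ annihilates $H^*(\partial X_K,W)$.
\end{lemma}
\begin{proof}
We use the usual d\'evissage of the boundary \cite[\S\S3--4]{NT16}: the stratification, the fibration of each stratum over the space of its Levi subgroup, Hochschild--Serre to trivialise the coefficients, and K\"unneth. It gives $H^*(\partial X_K,W)$ a filtration whose length is bounded in terms of $n$ and $F$. On each graded piece, the spherical operators outside a finite set act through the Satake map to $\bigotimes_s\bbT_s$. Here $n=\sum n_s$ is a proper partition and $\bbT_s$ is the Hecke algebra of a torsion cohomology group of $\GL_{n_s}$.

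By \cite[Thm.~5.4.1]{Sch}, there is a continuous $n_s$-dimensional determinant $D_s$ of $\Gamma$ valued in $\bbT_s/J_s$, where $J_s$ is nilpotent of bounded exponent. Twist the $D_s$ by suitable powers of $\epsilon$ and let $t$ be the sum of their traces. Then $T_u=t(\Frob_u)$ modulo the $J_s$. Over a field, the form $(g,g')\mapsto t(gg')$ has rank at most $\sum n_s^2<n^2$. So $\det(t(g_ig_j))$ is nilpotent in the ring which represents such tuples of determinants on the free monoid on $n^2$ letters. It is therefore nilpotent of universally bounded exponent. Only finitely many $D_s$ occur, all valued in finite rings, and we conclude by Chebotarev's theorem.
\end{proof}

\subsection{Unitary groups}
Let $\mathrm{U}(k,k)$ be the quasi-split unitary group of $F/F^+$, with $k\geq2$. Its locally symmetric spaces $\wt X$ have complex dimension $d=fk^2$. At a split place the group is $\GL_{2k}$, and we denote the operators introduced above by $\wt P_u$, $\wt P'_v$, $\wt P''_v$ and $\wt\Res_v$. Let $\ell\neq p$ be a prime which splits completely in $F$. Let $\delta_\ell$ be the product, over the places of $F^+$ above $\ell$, of $\prod_{i\neq j}(x_i/x_j-\ell)$, where the $x_i$ are the Satake parameters.

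\begin{theorem}[{\cite[\S2.2]{AHTWa}}]\label{thm:vanishing}
There is an integer $a=a(k,F,\ell)$ with the following property. Take a neat level which is hyperspecial above $\ell$. Let $W$ be a finitely generated $\O$-module on which the level acts continuously, and trivially above $\ell$. Then $(p\delta_\ell)^a$ annihilates $H^i(\wt X,W)$ for $i<d$ and $H^i_c(\wt X,W)$ for $i>d$. If $W$ is free over $\O$, it also annihilates the torsion of $H^d(\wt X,W)$.
\end{theorem}

The cited statement concerns the similitude Shimura variety, with constant artinian coefficients and arbitrary level away from $\ell$. At principal congruence level, $\wt X$ is open and closed in that variety. The version above follows by Hochschild--Serre and passage to the limit. The last sentence follows from the statement for $H^{d-1}(\wt X,W/p^j)$.

We also use Mok's endoscopic classification \cite{Mok}, whose remaining inputs are supplied by \cite{AGIKMS,HD}. For general $F$, the results of \cite{Sch} rest on it too.

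\begin{theorem}\label{thm:unitary}
Let $\pi$ be a discrete automorphic representation of $\mathrm{U}(k,k)$, cohomological of weight $\kappa$. Suppose that $\kappa$ is regular, or that $\pi$ is unramified above $\ell$ with $\delta_\ell(\pi)\neq0$. Then there is a semisimple $r(\pi)\colon\Gamma\to\GL_{2k}(\Qp)$ with $r(\pi)^{c,\vee}\cong r(\pi)\epsilon^{2k-1}$ and the following properties.
\begin{enumerate}
\item It is unramified at the places $u\nmid p$ where $F/F^+$ and $\pi$ are unramified.
\item If $u$ is split, then $\pi_u$ is tempered and $\WD(r(\pi)|_{\Gamma_{F_u}})^{F\text{-}\mathrm{ss}}\cong\rec^T(\pi_u)$.
\item At $v\mid p$ it has Hodge--Tate weights $\kappa_{\iota,i}+2k-i$. It becomes semistable over an extension of $F_v$ which depends only on the level of $\pi$ at the place below $v$.
\end{enumerate}
\end{theorem}
\begin{proof}
Either hypothesis forces the Arthur parameter of $\pi$ to be generic. Apply \cite{Car12,Car14} to suitable twists of its cuspidal summands. By \cite{Mok}, each local component of $\pi$ lies in the corresponding tempered packet. This gives everything but the last sentence. A tempered representation is a summand of the induction of a discrete series representation of a Levi subgroup, compatibly with parameters. By Harish-Chandra's finiteness theorem, only finitely many of these occur at a given level, up to unramified twist. So only finitely many inertial types occur.
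\end{proof}

\subsection{Limits of semistable representations}
Fix a finite extension of $\Q_p$. We write $\Phi$ for the linearised Frobenius on $D_{\mathrm{st}}$. Endomorphisms below commute with the Galois action.

\begin{lemma}\label{lem:Liu}
Let $\Lambda$ be a lattice in a continuous $p$-adic representation of its Galois group. Suppose that each $\Lambda/p^j$ is a quotient of a lattice $\Lambda_j$ in a semistable representation, with Hodge--Tate weights in a fixed interval. Then $\Lambda[1/p]$ is semistable.

Suppose in addition that $b_0,\dots,b_s\in\End(\Lambda)$ lift modulo $p^j$ to $b_{i,j}\in\End(\Lambda_j)$, and that $\sum_ib_{i,j}\Phi^i=0$ on $D_{\mathrm{st}}(\Lambda_j[1/p])$ for all $j$. Then $\sum_i b_i\Phi^i=0$ on $D_{\mathrm{st}}(\Lambda[1/p])$.
\end{lemma}
\begin{proof}
The first statement is the main theorem of \cite{Liu}. For the second, twist so that the weights lie in $[0,h]$. Let $\mathfrak M(\cdot)$ be the covariant Breuil--Kisin module \cite{Kis06}, so that $\mathfrak M/u$ is functorially a Frobenius-stable lattice in $D_{\mathrm{st}}$. Let $\Lambda_j'$ be the kernel of $\Lambda_j\to\Lambda/p^j$. Then $\mathfrak N=\mathfrak M(\Lambda_j)/\mathfrak M(\Lambda_j')$ and $\mathfrak M(\Lambda)/p^j$ are torsion Breuil--Kisin modules of height at most $h$ in the same \'etale $\varphi$-module. By \cite[Thm.~2.4.2]{Liu}, multiplication by $p^a$ carries each into the other, with $a$ independent of $j$. Hence multiplication by $p^{2a}$ on $\mathfrak M(\Lambda)/(u,p^j)$ factors through $\mathfrak N/u$, compatibly with $\Phi$ and the $b_i$. The relation holds on $\mathfrak N/u$, which is a quotient of $\mathfrak M(\Lambda_j)/u$. Now let $j\to\infty$.
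\end{proof}

\subsection{Selmer groups and the derived deformation ring}
Suppose that $\rho$ is absolutely irreducible. Let $S$ be a finite set of finite places containing those above $p$ and those where $\Pi$ ramifies. The Greenberg--Wiles formula and Theorem \ref{thm:lgc0} give
\begin{equation}\label{eq:GW}
\dim V_\Pi=l_0+\dim H^1_f(F,\ad\rho).
\end{equation}
For $v\in S$, let $R_v$ be the framed deformation ring of $\rho|_{\GFv}$ on artinian $E$-algebras, where for $v\mid p$ we allow only potentially semistable deformations. It has dimension $n^2$ if $v\nmid p$ and $n^2+[F_v:\Q_p]n(n-1)/2$ if $v\mid p$. If $\WD(\rho|_{\GFv})$ is generic, then $R_v$ is formally smooth, and its tangent vectors are the cocycles with class in $H^1_f(\GFv,\ad\rho)$. See \cite[\S3]{Kis08}, \cite[\S1]{All} and \cite{BG}. We let $\Rss$ be the derived deformation ring of $\rho$ with these local conditions \cite[\S3]{Mol}. Our $V_\Pi$ is the Selmer group for the orthogonal conditions, which is denoted $H^1_g(\GFS,\ad\rho(1))$ there.

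\begin{proposition}[{cf.~\cite[\S3.7]{Mol}}]\label{prop:derived}
Suppose that $\WD(\rho|_{\GFv})$ is generic for $v\in S$ and that $H^1_f(F,\ad\rho)=0$. Then $\Rss$ exists and is equivalent to $\Sym_E(V_\Pi[1])$, canonically up to homotopy. In particular $\pi_*(\Rss)\cong\bigwedge V_\Pi$.
\end{proposition}
\begin{proof}
The local conditions are formally smooth, so the tangent complex of the deformation functor is computed by the Selmer complex, as in \cite[\S\S2.4, 3.6, 3.7]{Mol}. This computation takes place in characteristic~0 and does not involve $\bar\rho$. By Poitou--Tate duality, its cohomology in degrees $-1,0,1,2$ is
\[
H^0(F,\ad\rho)/E=0,\qquad H^1_f(F,\ad\rho)=0,\qquad V_\Pi^\vee,\qquad H^0(F,\ad\rho(1))^\vee=0.
\]
So the functor is representable by Lurie's criterion, with $\pi_0=E$ and $\pi_1=V_\Pi$. The last identification defines a map $\Sym_E(V_\Pi[1])\to\Rss$. It is an isomorphism on tangent complexes, hence an equivalence.
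\end{proof}

\section{Degree shifting}\label{sec:shift}
In this section we assume (H) and that $\rho$ is absolutely irreducible. We fix the following data.
\begin{itemize}
\item A good level $K$ with $(\Pi^\infty)^K\neq0$.
\item Optionally, a split place $v_0$ such that $K_{v_0}$ and $K_{v_0^c}$ are Iwahori subgroups. It is used only in \S\ref{ssec:generic}.
\item A prime $\ell'\neq p$, not below $v_0$. We shrink $K$ above $\ell'$ so that all the levels below are neat.
\item The set $S$ of places above a finite set of primes, including $p$, $\ell'$, the primes ramified in $F$, and those above which $K$ is not maximal.
\item A prime $\ell$ which splits completely in $F$ and is not below $S$.
\end{itemize}
Let $\mathbf P=\mathbf M\mathbf U\subset \mathrm{U}(2n,2n)$ be the stabiliser of an isotropic subspace of dimension $n$. Then $\mathbf M=\Res_{F/F^+}\GL_n\times \mathrm{U}(n,n)$, the first factor acting on that subspace. The middle degrees for $\mathrm{U}(2n,2n)$ and $\mathrm{U}(n,n)$ are $d=4fn^2$ and $d'=fn^2$.

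\subsection{Choice of weights}
\begin{definition}
An integer $q\in[0,fn^2)$ is \emph{accessible} if $n\mid q+1$, or if condition (b) or (c) of (H) holds.
\end{definition}

\begin{lemma}\label{lem:weights}
Let $q$ be accessible and let $\bar v\mid p$ be a place of $F^+$. There are dominant weights $\mu$, $\kappa$, $\wt\lambda$ for $\GL_n/F$, $\mathrm{U}(n,n)$, $\mathrm{U}(2n,2n)$, with $\kappa$ regular, such that:
\begin{enumerate}
\item above $\bar v$ we have $V_\mu=V_\lambda\otimes\nu\circ\det$, where $\nu$ is the square of an algebraic character;
\item the central subgroup $\O_F^\times$ acts on $V_\mu$ by a character of infinite order;
\item $V_\mu\boxtimes V_\kappa$ occurs in $H^b(\operatorname{Lie}\mathbf U,V_{\wt\lambda})$ for $b=d-d'-(q+1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
At each embedding of $F^+$, add $(4n-1,\dots,0)$ to a weight of $\mathbf M$. We obtain three strictly decreasing sequences $\mathbf a,\mathbf b,\mathbf c$ of lengths $n,2n,n$. Suppose that their $4n$ entries are distinct. By Kostant's theorem, the weight then occurs in $H^b(\operatorname{Lie}\mathbf U,V_{\wt\lambda})$, where $\wt\lambda$ is obtained by sorting and $b$ is the total number of inversions in the words $\mathbf{abc}$. We may translate $\mathbf a$ and $\mathbf c$ by arbitrary even integers. For $\mathbf b$ we may take any sequence with gaps at least $2$.

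Place each of $\mathbf a$ and $\mathbf c$ entirely within a gap of $\mathbf b$ or beyond one of its ends. With $\mathbf a>\mathbf c$, the number of inversions can be any multiple of $n$ in $[0,2n^2]$. With $\mathbf a<\mathbf c$, it can be any multiple of $n$ in $[3n^2,5n^2]$. The totals obtainable from $f-1$ embeddings thus run from $0$ to $5(f-1)n^2$ in steps of at most $n^2$. Using the last embedding, we obtain every multiple of $n$ up to $(5f-3)n^2\geq3fn^2$. This covers $b$ if $n\mid q+1$.

In case (c) we can take the last embedding to be one where $\mathbf a$ has gaps at least $2$. In case (b) we can do the same, since $\mu$ is unrestricted away from $\bar v$. Put $\mathbf c$ below everything there, and allow one entry of $\mathbf b$ to lie in a gap of $\mathbf a$. This gives every integer in $[0,2n^2]$, and hence every $b\leq3fn^2$.

By Dirichlet's unit theorem, (2) holds unless $\sum\mathbf a-\sum\mathbf c$ is independent of the embedding. We avoid this by moving $\mathbf c$ at one embedding, within a gap chosen to be large.
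\end{proof}

Fix $q$, $\bar v$ and such weights. By limit multiplicities \cite{Sav}, there is a cuspidal representation $\pi_0$ of $\mathrm{U}(n,n)$ of weight $\kappa$ which is in the discrete series at infinity and has full level away from $\ell'$. We fix a neat level $K'$ for it, taken to be Iwahori at $v_0$, with locally symmetric space $X'$. Let $P_{0,u}$ be the eigenvalue of the Hecke polynomial on $\pi_0$, and put $r_0=r(\pi_0)\epsilon^{-n}$.

\subsection{The congruence}
Let $Q$ be a set of $r$ places of degree one, outside $S$ and prime to $\ell$, with distinct residue characteristics. For $v\in Q$ choose $\p_1\subset\p$ of type $(m_v,n-m_v)$ as above. Let $K_0(Q)\subset K$ have component $\p$ at each $v\in Q$, and put $\Delta=\prod_{v\in Q}\Delta_v$. We let $K_0(Q)$ act on a $\Delta$-module through the inverse of the natural map, so that the diamond operators act through the coefficients.

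Let $\bbT_Q$ be the commutative $\O[\Delta]$-algebra generated by the spherical operators outside $S\cup Q$, the Levi operators at $Q$, and the coefficients of $P_{v_0}$ and $P_{v_0^c}^\vee$.

Let $\chi\colon\Gamma\to(\O/p^N)^\times$ be a character which equals $\nu^{-1}$ on the local units above $\bar v$. We require it to be unramified above $\ell$, at $Q\cup Q^c$, and at $v_0,v_0^c$ if these are prime to $p$. It may ramify anywhere else. Put $\chi_u=\chi(\varpi_u)$, multiplied by $\nu(\varpi_u)$ if $u\mid\bar v$. Call a place \emph{good} if neither it nor its conjugate lies in $S\cup Q$ or is ramified for $\chi$.

Let $\wt\bbT$ be the $\O[\Delta]$-algebra of Hecke operators for $\mathrm{U}(2n,2n)$ generated by the spherical operators at good split places, the Levi operators of type $(m_v,4n-m_v)$ at $v\in Q$, and the coefficients of $\wt P_{v_0}$. If $v_0$ divides $p$ but not $\bar v$, we omit the last of these. Define $\mathcal S_\chi\colon\wt\bbT\to\bbT_Q/p^N$ by
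\begin{equation}\label{eq:satake}
\wt P_u\longmapsto P_u^{[q_u^{3n}\chi_u]}\cdot P_{0,u}^{[q_u^n]}\cdot(P_{u^c}^\vee)^{[q_u^{n-1}/\chi_{u^c}]}.
\end{equation}
For $v\in Q$ we use the same formula with $P_v=P_v'P_v''$: the image of $\wt P'_v$ is the factor coming from $P_v'$, and the image of $\wt P_v''$ is the rest. Put $\mathfrak d=\delta_\ell\prod_{v\in Q}\wt\Res_v$.

The proof below specifies a level at $\bar v$, independent of $N$, $Q$ and $\chi$. Consider the discrete representations $\pi$ of $\mathrm{U}(2n,2n)$ of weight $\wt\lambda$, and vectors in them which have this level at $\bar v$, level $\p_1$ at $Q$, Iwahori level at $v_0$ if it is in use, and hyperspecial level at good places. An \emph{automorphic quotient} of $\wt\bbT$ is its image $B$ under finitely many systems of eigenvalues on such vectors, each with $\mathfrak d\neq0$. It is finite and flat over $\O$. By Chebotarev's theorem, the traces of the $r(\pi)$ form a continuous pseudocharacter $\wt t\colon\Gamma\to B$.

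\begin{proposition}\label{prop:shift}
There is an integer $a$, depending on $r$ but not on $N$, $Q$ or $\chi$, with the following property. For every surjection $W'\to W$ of finite $(\O/p^N)[\Delta]$-modules, there are an automorphic quotient $\wt\bbT/\wt I$ and a spherical operator $\theta\in\bbT_Q$ such that:
\begin{enumerate}
\item the eigenvalue of $\theta$ on $\Pi$ divides $p^a$ in $\O/p^N$;
\item $\theta\,\mathcal S_\chi(\mathfrak d^a\wt I)$ annihilates the cokernel of
\[
H^q(X_{K_0(Q)},V_\lambda^\circ\otimes W')\to H^q(X_{K_0(Q)},V_\lambda^\circ\otimes W).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Write $X=X_{K_0(Q)}$. A \emph{constant} is a non-zero quantity independent of $N,Q,\chi,W',W$.

\textbf{Step 1: Passage to a lattice.} Multiplication by $\chi\circ\det$ identifies the cohomology of $V_\lambda^\circ\otimes W$ with that of $V^\circ_\lambda\otimes\chi^{-1}\otimes W$. It multiplies the roots of the Hecke polynomials at $u$ by $\chi_u$. Let $Y$ be the part of $V_\lambda^\circ\otimes V_\mu^{\circ\vee}\otimes\chi^{-1}$ away from $\bar v$. This is a finite smooth module on which the level above $\bar v$ acts trivially. By Lemma \ref{lem:weights}(1), coevaluation and evaluation give maps
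\[
V_\lambda^\circ\otimes\chi^{-1}\to V_\mu^\circ\otimes Y\to V_\lambda^\circ\otimes\chi^{-1}
\]
whose composite is a constant. So it suffices to treat the cokernel for $V_\mu^\circ\otimes Y$, with the map $\mathcal S$ obtained by omitting $\chi$ from \eqref{eq:satake}.

The level acts on $Y\otimes W'$ through a product of finite quotients of its local components. These can be taken to be $\Delta_v$ at $v\in Q$, and trivial above $\bar v$, at good places and at the other places where we use Hecke operators. Choose a finite free module $L'$ over the group ring of this product and a surjection $L'\to Y\otimes W'$. Let $L$ be the kernel of $L'\to Y\otimes W$. Our cokernel is a quotient of the cokernel of $H^q(X,V_\mu^\circ\otimes L')\to H^q(X,V_\mu^\circ\otimes Y\otimes W)$, and the latter embeds in
\[
H=H^{q+1}(X,V_\mu^\circ\otimes L).
\]
It is therefore enough to annihilate $H$.

\textbf{Step 2: Compact supports.} A central unit which lies in the level acts trivially on cohomology. By Lemma \ref{lem:weights}(2), the usual, compactly supported and boundary cohomology of $V_\mu^\circ\otimes L$ are therefore all finite. In particular, the boundary cohomology embeds in that of $V^\circ_\mu\otimes L/p^j$ for large $j$. Fix $g_1,\dots,g_{n^2}$ such that the $\rho(g_i)$ form a basis of $M_n(E)$. Apply Lemma \ref{lem:boundary}, with $\Gamma'$ in the kernels of $\chi$ and of $\rho\bmod p^N$. We obtain an operator $\theta_0$ such that $\theta_0H$ comes from $H_c^{q+1}$. After undoing the twist, its eigenvalue on $\Pi$ is congruent modulo $p^N$ to a unit times a fixed power of the constant $\det(\tr\rho(g_ig_j))$.

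\textbf{Step 3: The boundary stratum.} Choose a level $\wt K$ for $\mathrm{U}(2n,2n)$ whose intersection with $\mathbf P$ is $(K_0(Q)\times K')\ltimes\mathbf U(\widehat\O_{F^+})$. We take it hyperspecial at good places, parahoric at $Q$, and Iwahori at $v_0$ if it is in use. At each remaining place, we take the product of the indicated subgroup of $\mathbf P$ with a deep principal congruence subgroup. Then $L$ extends to a $\wt K$-module. As $L$ is trivial above $\bar v$, the group $\wt K_{\bar v}$ can be fixed once and for all. Put $\wt V=V^\circ_{\wt\lambda}\otimes L$.

Since $\mathbf P$ is maximal, its locally symmetric space $X^{\mathbf P}$ is open in $\partial\wt X$. It fibres over $X\times X'$ in compact nilmanifolds. With $U_p=\mathbf U(\O_{F^+}\otimes\Z_p)$, we have
\[
R\Gamma(X^{\mathbf P},\wt V)=R\Gamma\big(X\times X',R\Gamma(U_p,V^\circ_{\wt\lambda})\otimes L\big),
\]
and likewise with compact supports. After inverting $p$, the cohomology of $R\Gamma(U_p,V^\circ_{\wt\lambda})$ is a multiplicity-free sum of algebraic representations, by Kostant's theorem. By Lazard's comparison with Lie algebra cohomology, all continuous Ext groups between two distinct summands vanish, over any open subgroup of $K_p\times K'_p$. So the complex splits uniquely after inverting $p$. Clearing denominators gives maps
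\[
(V_\mu^\circ\boxtimes V_\kappa^\circ)[-b]\to R\Gamma(U_p,V^\circ_{\wt\lambda})\to(V_\mu^\circ\boxtimes V_\kappa^\circ)[-b]
\]
whose composite is a constant. By uniqueness, they respect the Hecke action at $v_0$ if $v_0\mid\bar v$.

As $\pi_0$ is cuspidal, we can fix $\omega\in H_c^{d'}(X',V_\kappa^\circ)$ and an integral homology class $\omega'$ with the Hecke eigenvalues of $\pi_0$, such that $\langle\omega,\omega'\rangle\neq0$. Recall that $(q+1)+d'+b=d$. The cross product with $\omega$ and the slant product with $\omega'$ give maps
\[
H_c^{q+1}(X,V_\mu^\circ\otimes L)\to H^d_c(X^{\mathbf P},\wt V)\to H^d(\partial\wt X,\wt V)\to H^d(X^{\mathbf P},\wt V)\to H.
\]
Their composite is a constant times the natural map.

The resulting map $\operatorname{res}\colon H^d(\wt X,\wt V)\to H$ is equivariant for $\mathcal S$. Indeed, our operators are built from double cosets with representatives in $\mathbf P$, and from inverses of such. These act on $X^{\mathbf P}$ by the unnormalised Satake transform \cite[\S2.1]{ACC}, which is \eqref{eq:satake} without $\chi$.

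\textbf{Step 4: Lifting.} Let $\wt H\subset H^d(\wt X,\wt V)$ consist of the classes whose restriction to the boundary is torsion. Then $\wt H[1/p]$ is the interior cohomology, which is a direct sum of contributions from the discrete spectrum. Take a large constant $a_1$, and let $\wt I$ be the annihilator of $\mathfrak d^{a_1}\wt H[1/p]$. By Lemma \ref{lem:parahoric}, $\wt\bbT/\wt I$ is an automorphic quotient.

The boundary classes constructed in Step 3 are torsion by Step 2. By Theorem \ref{thm:vanishing} for $H_c^{d+1}$, they lift to $\wt H$ after multiplication by $(p\delta_\ell)^{a_1}$. Hence $\operatorname{res}(\wt H)$ contains a constant multiple of $\theta_0\mathcal S(\delta_\ell)^{a_1}H$. On the other hand, $\mathfrak d^{a_1}\wt I\wt H$ is torsion, so the same theorem shows that $(p\delta_\ell)^{a_1}$ annihilates it. Thus a constant multiple of $\theta_0\mathcal S(\mathfrak d^{3a_1}\wt I)$ annihilates $H$.
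\end{proof}

\section{Moduli of Weil--Deligne representations}\label{sec:WD}
This section is local, and we work over $\Qp$. Fix a finite place $v$ and let
\[
\cX_n=\{(\Phi,\mathsf N)\in\GL_n\times M_n:\mathsf N\Phi=q_v\Phi\mathsf N\}.
\]
We recall some standard facts \cite[\S1.1]{All}, \cite[\S2]{BG}. The locus where $\mathsf N$ lies in a given nilpotent class is irreducible of dimension $n^2$, and the closures of these loci are the irreducible components. At the generic point of a component, $\Phi$ has distinct eigenvalues and the representation is generic. The scheme is smooth at every generic representation. A generic representation with $\Phi$ semisimple is determined up to isomorphism by $\Phi$, and these are the parameters of the generic Iwahori-spherical representations of $\GL_n(F_v)$.

A \emph{branch} at a closed point $W$ is a reduced irreducible component of the spectrum of the completed local ring. Since the residue field is algebraically closed, completed products of integral formal schemes are integral. Each branch is stable under the twists $\Phi\mapsto(1+s)\Phi$.

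The generalised eigenspaces of $\Phi$ on $W$ lift to the completed local ring. Let $\bar\Phi$ act by $\alpha$ on the summand belonging to the eigenvalue $\alpha$. For a point $z$ of the spectrum, with representation $W_z$, put $\overline W_z=(\bar\Phi,\mathsf N_z)$. We call $z$ \emph{maximal} if $\overline W_z$ is generic. A branch is \emph{maximal} if its generic point is.

\begin{lemma}\label{lem:maximal}
\begin{enumerate}
\item If $z$ lies on a maximal branch and $W_z$ is generic, then $z$ is maximal.
\item Consider a point of the completion of $\cX_n\times\cX_n$ at $(W,W)$ whose projections $z,z'$ are maximal. Then $\Hom(W_z,W_{z'}(1))=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The point $z$ is smooth, so the only component through it is the one belonging to the class of $\mathsf N_z$. Hence the powers of $\mathsf N$ have the same ranks at $z$ as at the generic point $\eta$ of the branch. By semicontinuity this also holds on each eigenspace of $\bar\Phi$. These ranks determine $(\bar\Phi,\mathsf N)$ up to isomorphism, so $\overline W_z$ and $\overline W_\eta$ are geometrically isomorphic.

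(2) A morphism respects the lifted decompositions, so it is also a morphism $\overline W_z\to\overline W_{z'}(1)$. The representations $\overline W_z$ and $\overline W_{z'}$ are generic with the same semisimple Frobenius. They are therefore isomorphic, and the morphism is zero.
\end{proof}

\begin{proposition}\label{prop:singular}
Suppose that $W\in\cX_n(\Qp)$ is not generic, and let $k\geq2$. Every maximal branch $Z$ of $\cX_{nk}$ at $W^{\oplus k}$ has embedding dimension at least $k(k-1)(n^2+1)$.
\end{proposition}
\begin{proof}
The connected group $\GL_k$ fixes $W^{\oplus k}$, so it preserves $Z$. The non-zero weights of its diagonal torus on the cotangent space of $Z$ are roots, all with the same multiplicity $s$. Suppose for a contradiction that $s\leq n^2$.

The fixed locus of the torus in $Z$ is cut out by $k(k-1)s$ equations, so its dimension is at least $k^2n^2-k(k-1)n^2=kn^2$. It lies in the completion of $\cX_n^k$. Hence it contains a product $Y=Y_1\times\dots\times Y_k$ of branches at $W$. Write $W_i$ for the representation on $Y_i$. At the generic point $y$ of $Y$, each $W_i$ is generic. Moreover $\Hom(W_i,W_j(1))=0$ there for $i\neq j$, since the factors can be twisted independently. So $\cX_{nk}$ is smooth at $y$, and its completion agrees with $Z$ near $y$. By Lemma \ref{lem:maximal}(1), $y$ is maximal. Hence each $Y_i$ is maximal.

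Take the conormal module of the fixed locus in the completion of $\cX_{nk}$, and restrict its $(1,2)$-weight space to $Y$. The result $\mathscr N$ has a presentation
\[
\O_Y^{n^2}\xrightarrow{\ J\ }\O_Y^{2n^2}\to\mathscr N\to0.
\]
The generators are the $(1,2)$-blocks of $\Phi$ and $\mathsf N$, and the relations are the $(1,2)$-block of the defining equation. Linearising that equation identifies the kernel of $J$ at a point with $\Hom(W_1,W_2(1))$.

The same construction for $Z$ gives a quotient of $\mathscr N$ which agrees with $\mathscr N$ at $y$. It has generic rank $n^2$ and at most $s\leq n^2$ generators, so it is free of rank $n^2$. Therefore $J$ takes values in a free summand of rank $n^2$, and the locus $\Hom(W_1,W_2(1))\neq0$ is cut out by a single determinant. This locus contains the closed point, because $W$ is not generic. So it contains an irreducible divisor $D\subset Y$.

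By Lemma \ref{lem:maximal}(2), $D$ cannot dominate both $Y_1$ and $Y_2$. It is thus the inverse image of a closed subset of one of them, and is stable under twisting the other factor. But then $W_1$ and $W_2(1)$ have no common Frobenius eigenvalue at the generic point of $D$, a contradiction.
\end{proof}

\section{Patching and Venkatesh's conjecture}\label{sec:main}
Fix a generator $(\zeta_{p^N})$ of $\Z_p(1)$. Let $h\in\Gamma_{F_\infty}$, let $\alpha$ be an eigenvalue of $\rho(h)$, and let $\pr_\alpha$ be the projector onto its generalised eigenspace. We have a linear form
\[
\ev_{h,\alpha}\colon H^1(F,\ad\rho(1))\to E,\qquad z\mapsto\tr(\pr_\alpha z(h)).
\]
A \emph{Taylor--Wiles sequence} of type $(h,\alpha)$ is a sequence $\bv=(v_N)$ of places of degree one with $q_{v_N}\equiv1\bmod p^N$, together with places of $\overline F$ above them and Frobenius lifts $\phi_{v_N}$ converging to $h$. In \S\ref{ssec:patching} we attach to $\bv$ and an ultrafilter a derived Hecke operator $\partial_\bv$, of degree one on the space $\mathscr H^*$ of \eqref{eq:coh}.

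\begin{theorem}\label{thm:main}
Let $F$ be an imaginary CM field and $p$ a prime. Let $\Pi$ be a regular algebraic cuspidal representation of $\GL_n(\mathbb A_F)$ such that $\rho|_{\Gamma_{F_\infty}}$ is absolutely irreducible.
\begin{enumerate}
\item The representation $\WD(\rho|_{\GFv})$ is generic for every finite place $v$, and $H^1_f(F,\ad\rho)=0$. Consequently $\dim V_\Pi=l_0$ and $\pi_*(\Rss)\cong\bigwedge V_\Pi$ canonically.
\end{enumerate}
Suppose also that \textup{(H)} holds, and let $K$ and $\sigma$ be as in \eqref{eq:coh}.
\begin{enumerate}
\setcounter{enumi}{1}
\item There is a unique linear map $w\mapsto\partial_w$ from $V_\Pi^\vee$ to $\End(\mathscr H^*)$ such that $\partial_\bv=\partial_{\ev_{h,\alpha}}$ for every Taylor--Wiles sequence $\bv$ of type $(h,\alpha)$ and every non-principal ultrafilter. It makes $\mathscr H^*$ a free $\bigwedge V_\Pi^\vee$-module of rank one.
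\item There is a unique graded action of $\pi_*(\Rss)$ on $H_*(X_K,V_\lambda\otimes\sigma)_\Pi$ for which the transposes of the $\partial_w$ satisfy
\[
\partial_w^t\circ z+z\circ\partial_w^t=w(z)\qquad(z\in V_\Pi,\ w\in V_\Pi^\vee).
\]
The homology is freely generated by its part in degree $q_0$. The action commutes with all Hecke operators and with change of level, and it is induced by an action of $\Rss$ on the $\Pi$-part of the chain complex. It agrees with the action of the Tor algebra obtained by patching along any full Taylor--Wiles datum.
\end{enumerate}
\end{theorem}

\begin{remark}
The conjecture predicts these statements with no hypotheses, and we fall short of this in two ways.
\begin{itemize}
\item \emph{Irreducibility.} We need $\rho$ to be irreducible in order to define $\Rss$; this is expected always to hold. We need irreducibility over $F_\infty$ in Proposition \ref{prop:TW}.
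\item \emph{Condition \textup{(H)}.} It excludes imaginary quadratic fields. The only other excluded case is the one where $2\leq f\leq n$, there is a single place of $F^+$ above $p$, and no $\lambda_\iota$ is regular.
\end{itemize}
We do not address the conjecture of \cite{PV} that the action preserves a rational structure.
\end{remark}

From now on $\rho|_{\Gamma_{F_\infty}}$ is absolutely irreducible. Up to and including Lemma \ref{lem:branch}, we assume (H) and keep the data of Section \ref{sec:shift}.

\subsection{Taylor--Wiles primes}
\begin{definition}
A \emph{Taylor--Wiles datum} is a family $\bv_1,\dots,\bv_r$ of Taylor--Wiles sequences, of types $(h_i,\alpha_i)$, whose $N$th terms have distinct residue characteristics for each $N$. It is \emph{full} if the forms $\ev_i=\ev_{h_i,\alpha_i}$ embed $H^1(\GFS,\ad\rho(1))$ in $E^r$.
\end{definition}

As in \cite{Tho}, we do not ask $\rho(h_i)$ to be regular.

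\begin{proposition}\label{prop:TW}
Full Taylor--Wiles data exist. Their $N$th terms can be chosen to avoid any given finite set of residue characteristics, for each $N$.
\end{proposition}
\begin{proof}
By Chebotarev's theorem it suffices to find, for each class $z\neq0$, a pair with $\ev_{h,\alpha}(z)\neq0$. Let $G$ be the image of $\rho\oplus\epsilon$ and $\Gamma'$ its kernel. The Lie algebra of $G$ is a semisimple $G$-module, and $d\epsilon$ is a non-zero invariant form on it. So it contains an invariant vector on which $d\epsilon\neq0$. Exponentiating a small multiple gives a central element of $G$ which acts on $\ad\rho(1)$ by a scalar different from $1$. Hence $H^1(G,\ad\rho(1))=0$, and there is $g\in\Gamma'$ with $z(g)\neq0$.

The Zariski closure of $\rho(\Gamma_{F_\infty})$ is reductive, so the semisimple elements of $\rho(\Gamma_{F_\infty})$ are dense in it. By Burnside's theorem they span $M_n(E)$, and hence so do their spectral projectors. Choose $(h,\alpha)$ with $\tr(\pr_\alpha z(g))\neq0$. Since $z(gh)=z(g)+z(h)$, one of $(h,\alpha)$ and $(gh,\alpha)$ has the required property.
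\end{proof}

\subsection{Patching}\label{ssec:patching}
We use ultrapatching in characteristic 0, in the spirit of \cite{Pan,NT23,AHTWb}. Fix a Taylor--Wiles datum and a non-principal ultrafilter $\cF$ on $\mathbb N$. ``Most $N$'' refers to $\cF$, and we ignore finitely many $N$ without comment.

Let $Q_N=\{v_{1,N},\dots,v_{r,N}\}$. At $v=v_{i,N}$ we use the parahoric of type $(m_i,n-m_i)$, where $m_i$ is the multiplicity of $\alpha_i$. We define $\log\colon k(v)^\times\to\Delta_v=\Z/p^N$ by $x^{(q_v-1)/p^N}=\zeta_{p^N}^{\log x}$. Put
\[
X_N=X_{K_0(Q_N)},\qquad\bT=\prod_N\bbT_{Q_N},\qquad\Sinf=E[[y_1,\dots,y_r]],
\]
and let $\m$ be the maximal ideal of $\Sinf$. We identify $1+y_i$ with the generator of $\Delta_{v_{i,N}}$.

Given inverse systems $(H_{N,j})_j$ of $\O$-modules, defined for $N$ large in terms of $j$, set
\[
\Pat(H_{N,j})=\Big(\varprojlim_j\prod_{\cF}H_{N,j}\Big)[1/p].
\]
This functor is exact, because the countable saturation of ultraproducts forces $\varprojlim^1$ to vanish. An $\Sinf$-module $M$ of finite length contains an $\O[y_1,\dots,y_r]$-stable lattice $M^\circ$, and $M^\circ/p^j$ is a $\Delta$-module for large $N$. We put
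\[
\mathbf H^*(M)=\Pat\big(H^*(X_N,V_\lambda^\circ\otimes M^\circ/p^j)\big).
\]
It is independent of $M^\circ$. It carries commuting actions of $\bT$ and of the Hecke algebra $\mathcal H_S$ of level $K_S$ over $E$.

\begin{lemma}\label{lem:e}
There is an element $e=p^{-a}(e_N)\in\bT[1/p]$, independent of $\cF$, with the following properties.
\begin{enumerate}
\item It acts on $\mathbf H^*(E)$ as an idempotent. Pullback followed by $e$ identifies $H^*(X_K,V_\lambda)_\Pi$ with its image, on which $(P'_{v_{i,N}})_N$ acts as $(X-\alpha_i)^{m_i}$.
\item If $M^\circ$ has rank $k$, then for $N$ large in terms of $j$, the number of generators of the $\O$-module $e_N^kH^*(X_N,V_\lambda^\circ\otimes M^\circ/p^j)$ is bounded independently of $N$ and $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the resultant identity of \cite[\S2]{Tho}. We take $r=1$; in general one takes tensor products over $i$. Modulo $q_v-1$, the Iwahori--Hecke algebra is the group algebra of $\Z^n\rtimes\mathfrak S_n$. Let $H=H^*(X_K,V_\lambda)$. After applying $\Pat$, the spaces $H$ and $\mathbf H^*(E)$ are the invariants of $\mathfrak S_n$ and of $\mathfrak S'=\mathfrak S_m\times\mathfrak S_{n-m}$ in the cohomology at Iwahori level. The trace $\operatorname{Tr}$ is the sum over $\mathfrak S_n/\mathfrak S'$. The spherical and Levi operators act through the corresponding rings of invariants $\mathcal Z\subset\mathcal A$ in $E[x_1^{\pm1},\dots,x_n^{\pm1}]$. Write
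\[
\prod_{i\leq m<i'}(x_i\otimes1-1\otimes x_{i'})=\sum_sa_s\otimes b_s\in\mathcal A\otimes\mathcal A.
\]
Then $\sum_s a_s\,w(b_s)$ equals $\mathfrak r=\Res(P',P'')$ for $w\in\mathfrak S'$, and is zero otherwise. Consequently the natural map $\mathcal A\otimes_{\mathcal Z}H\to\mathbf H^*(E)$ and the map $x\mapsto\sum_s a_s\otimes\operatorname{Tr}(b_sx)$ compose to $\mathfrak r$ in both orders.

On $H_\Pi$, the ring $\mathcal Z$ acts through the characteristic polynomial of $\rho(h)$. The factorisation with $P'=(X-\alpha)^m$ has $\mathfrak r\neq0$, so it is a reduced point of the fibre of $\mathcal A$. It defines a summand of $\mathcal A\otimes_{\mathcal Z}H$ isomorphic to $H_\Pi$. Choose an element $e'$, built from $\mathcal A$ and from fixed spherical operators, which acts as $\mathfrak r^{-1}$ on this summand and as zero on its complement. Then $e=e'\mathfrak r$ satisfies (1).

The same identities hold modulo $p^j$ for large $N$, up to a fixed power of $p$. Thus we can arrange that $e_N$, acting on $H^*(X_N,V_\lambda^\circ/p^j)$, factors through a fixed number of copies of $H^*(X_K,V_\lambda^\circ/p^j)$. This proves (2) for $k=1$. The general case follows by filtering $M^\circ$ with graded pieces $\O$, as in \cite[\S2]{AHTWb}, since a submodule of an $\O$-module with $s$ generators has at most $s$ generators.
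\end{proof}

The character $\log\circ\det$ of the first block at $v_{i,N}$ gives a class in $H^1(X_N,\Z/p^N)$. The cup product with these classes is, up to sign, the connecting map for the extension $E[y_i]/(y_i^2)$ of $E$ by $E$. It therefore commutes with $e$, and defines the \emph{derived Hecke operator} $\partial_{\bv_i}$ on $H^*(X_K,V_\lambda)_\Pi$; compare \cite{Ven}. The cup product commutes with pullback and with Hecke operators at all other places. So $\partial_{\bv_i}$ does not depend on the other sequences in the datum, and it comes from an operator on $\mathscr H^*$ which does not depend on $K$.

\begin{proposition}\label{prop:C}
There is a minimal complex $C$ of finite free $\Sinf$-modules, with commuting actions of $\bT$ and $\mathcal H_S$ in the derived category, such that:
\begin{enumerate}
\item for $M$ of finite length, $H^*(C\otimes M)$ is naturally the summand of $\mathbf H^*(M)$ on which $e$ is invertible;
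\item $C\otimes E=H^*(X_K,V_\lambda)_\Pi$, and the differential is $\sum_iy_i\partial_{\bv_i}$ modulo $\m^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply $\Pat$ to the cochain complexes of finite triangulations of the Borel--Serre compactifications. We obtain a bounded complex $D(M)$ which computes $\mathbf H^*(M)$ and is exact in $M$. Hence $D_k=D(\Sinf/\m^k)$ is a complex of free $\Sinf/\m^k$-modules, and $D(M)=D_k\otimes M$ when $\m^kM=0$. The Hecke operators act on $D_k$ up to homotopy.

Since $e^2-e$ is null-homotopic on $D_1$, it is nilpotent on $D_k$ up to homotopy. So $e$ determines an idempotent, which splits in the derived category. Its image is finite-dimensional modulo $\m$, and is therefore represented by a finite minimal complex $C_k$. By uniqueness of minimal complexes, $C_{k+1}/\m^k\cong C_k$. Put $C=\varprojlim C_k$. The actions pass to the limit by the Mittag-Leffler condition. The linear part of the differential is the connecting map for $\Sinf/\m^2$, which gives (2) after changing the sign of the differential if necessary.
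\end{proof}

Let $\bbT_\infty$ be the $\Sinf$-algebra of derived endomorphisms of $C$ generated by $\bT$. It is finite and local, with residue field $E$.

\subsection{Galois representations}
Put $\bGa=\prod_N\Gamma$. We regard representations of $\Gamma$ as representations of $\bGa$ through $\lim_\cF\colon\bGa\to\Gamma$. A \emph{limit function} on $\bGa$, valued in a finite-dimensional $E$-vector space, is one of the form $(g_N)\mapsto\lim_\cF t_N(g_N)$ with the $t_N$ continuous and uniformly bounded. A \emph{limit representation} is one whose matrix entries are limit functions. We use two elementary facts.

First, given finitely many limit functions, an element $g\in\bGa$ and finite sets of places $\Sigma_N$, there are split places $u_N\notin\Sigma_N$ such that the functions take the same values at $g$ and at $(\Frob_{u_N})$. This is Chebotarev's theorem.

Second, a limit representation preserves a lattice, and modulo $p^j$ it is an ultraproduct of continuous representations of $\Gamma$. Indeed, if multiplicativity failed for most $N$, the counterexamples would form a counterexample in $\bGa$. As $\GFv$ is topologically finitely generated, the restrictions of these representations to $\GFv$ coincide for most $N$. So a limit representation restricts to a continuous representation of each $\GFv$.

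\begin{theorem}\label{thm:galois}
Let $q$ be accessible and let $M'\to M$ be a surjection of $\Sinf$-modules of finite length. Let $A$ be a non-zero quotient of the image of $\bbT_\infty$ in the endomorphisms of
\[
\cQ=\coker\big(H^q(C\otimes M')\to H^q(C\otimes M)\big).
\]
Then there is a limit representation $\rho_A\colon\bGa\to\GL_n(A)$ lifting $\rho$, with the following properties.
\begin{enumerate}
\item For any places $u_N\notin S\cup Q_N$, it is trivial on $\prod_NI_{u_N}$.
\item For $\gamma\in\prod_NI_{v_{i,N}}$ we have $\rho_A(\gamma)=1+(\langle\gamma\rangle-1)\pr_i$, where $\pr_i$ is the spectral projector of $\rho_A((\phi_{v_{i,N}}))$ lifting $\pr_{\alpha_i}$.
\item It is potentially semistable at every $v\mid p$.
\item The polynomial $P_{v_0}\in A[X]$ annihilates Frobenius on $\WD(\rho_A|_{\Gamma_{F_{v_0}}})$.
\end{enumerate}
Up to conjugacy, $\rho_A$ depends only on the map $x\colon\bT\to A$, compatibly with passage to quotients.
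\end{theorem}
\begin{proof}
\textbf{Step 1: $x$ comes from finite level.} Let $I_{N,j}\subset\bbT_{Q_N}$ be the annihilator of the modules of Lemma \ref{lem:e}(2) with exponents at most $j$. Its index is bounded independently of $N$. The profinite ring $\varprojlim_j\prod_\cF\bbT_{Q_N}/I_{N,j}$ acts continuously on the limit of the ultraproducts of these modules. That limit is a finitely generated $\O$-module, and it contains $H^q(C\otimes M)$ after inverting $p$. Hence $A^\circ=x(\bT)$ is an order in $A$, and $x\bmod p^j$ is the ultraproduct of ring homomorphisms $x_{N,j}\colon\bbT_{Q_N}\to A^\circ/p^j$.

\textbf{Step 2: Pseudocharacters of dimension $4n$.} Fix $\bar v\mid p$ and the corresponding choices of Section \ref{sec:shift}. Fix a quadratic character $\psi$ of $\Gamma$ which is unramified at $S$ and above $\ell$, and is ramified at some place $u_0$ but not at $u_0^c$.

Let $\xi\in\O^\times$ be a square. By the Grunwald--Wang theorem \cite[Ch.~X]{AT}, any finite family of squares of local characters with values in $(\O/p^N)^\times$ comes from a global character. So there are characters $\chi_N$ as in Proposition \ref{prop:shift} which take the value $\xi$ on our uniformisers above $\bar v$ and $\ell$, at $Q_N\cup Q_N^c$, and at $v_0,v_0^c$. We take them unramified at $u_0$ and $u_0^c$. We are free to make $\chi_N$ unramified at finitely many further places prime to $p$. Let $\chi\colon\bGa\to\O^\times$ be their limit.

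The roots of the three factors in \eqref{eq:satake} are scaled by $\xi$, $1$ and $\xi^{-1}$. Above $\ell$, no two roots within one factor have ratio $\ell$, because $\Pi$ is generic and $\pi_0$ is tempered there. At $Q_N$ we have $q_v\to1$, and $\alpha_i$ is not a root of the limit of $P''_v$. So for all but finitely many $\xi$, the elements $\mathcal S_\chi(\mathfrak d)$ and $\mathcal S_{\chi\psi}(\mathfrak d)$ map to units of $\bbT_\infty$. Similarly we may assume that the first factor of $\mathcal S_\chi(\wt P_{v_0})$ is residually coprime to the other two.

Choose lattices with $M'^\circ\to M^\circ$ surjective. For each $N$, apply Proposition \ref{prop:shift} to the sum of the maps $M'^\circ/p^j\to M^\circ/p^j$, over those $j\leq N$ for which these are $\Delta$-modules. We obtain automorphic quotients $B_N=\wt\bbT/\wt I_N$, with pseudocharacters $\wt t_N$, and an element $(\theta_N)$ which maps to a unit of $\bbT_\infty$. Let $J_N\subset\bbT_{Q_N}$ be generated by $p^N$ and $\mathcal S_{\chi_N}(\wt I_N)$. Since $\Pat$ is exact, $\prod_NJ_N$ annihilates $\cQ$. So we obtain a pseudocharacter
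\[
\bt_\chi\colon\bGa\to\prod_NB_N\to A.
\]
It is a limit function by Step 1. By \eqref{eq:satake}, it is residually the trace of
\[
\rho_1\oplus r_0\oplus\rho_2,\qquad\rho_1=\rho\chi\epsilon^{-3n},\quad\rho_2=(\rho\chi)^{c,\vee}\epsilon^{1-n}.
\]
Above $\bar v$ the Hodge--Tate weights of this sum are the entries of $\mathbf{abc}$, so the sum is multiplicity-free. In the same way we obtain $\bt_{\chi\psi}$.

\textbf{Step 3: Splitting.} As in \cite{HLTT,Sch}, we use twisting to separate the summands. Put $t_0=\tr r_0$ and $\psi'=\psi\psi^c$. At a sequence of Frobenius elements at good split places $u_N$, formula \eqref{eq:satake} reads
\begin{equation}\label{eq:twist}
\bt_\chi=b_1+t_0+b_2,\qquad\bt_{\chi\psi}=\psi b_1+t_0+\psi^cb_2,
\end{equation}
where $b_1=\chi\epsilon^{-3n}x((T_{u_N}))$ and $b_2\in A$. By Chebotarev's theorem we deduce, on all of $\bGa$,
\[
\bt_\chi+\psi'\bt_\chi+\psi t_0+\psi^ct_0=\psi\bt_{\chi\psi}+\psi^c\bt_{\chi\psi}+t_0+\psi't_0.
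\]
This pseudocharacter is residually multiplicity-free, as one sees from the ramification at $u_0$ and $u_0^c$. The two sides decompose it according to two partitions of its residual constituents. By the description of reducibility ideals in \cite[Prop.~1.5.1]{BC}, it also decomposes according to their common refinement, and it does so uniquely. In this refinement $\rho_1$, $\rho_2$, $r_0$ and their twists all lie in different parts. Hence there are lifts $r_1,r_2$ of $\rho_1,\rho_2$ to $A$ with
\[
\bt_\chi=\tr r_1+t_0+\tr r_2,\qquad\bt_{\chi\psi}=\psi\tr r_1+t_0+\psi^c\tr r_2.
\]
Uniqueness and Theorem \ref{thm:unitary} also give $r_2\cong r_1^{c,\vee}\epsilon^{1-4n}$.

The algebra $A[\bGa]$ surjects onto the product of the matrix algebras of $r_1$, $r_2$ and the constituents of $r_0\otimes A$. So the entries of $r_1$ are linear combinations of translates of $\bt_\chi$, and hence are limit functions. For the same reason, any element of the kernel of $\bt_\chi$ acts as zero in $r_1$ and $r_2$.

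Put $\rho_A=r_1\chi^{-1}\epsilon^{3n}$. Comparison with \eqref{eq:twist} shows that $\tr\rho_A((\Frob_{u_N}))=x((T_{u_N}))$ whenever $\psi'(\Frob_{u_N})=-1$. Let $\rho_A'$ be obtained from other choices of $q$, $M$, $\bar v$ and $\chi$. The two traces then agree on the coset $\psi'=-1$, so
\[
\tr\rho_A+\psi'\tr\rho'_A=\tr\rho_A'+\psi'\tr\rho_A.
\]
By uniqueness of decompositions, $\rho_A\cong\rho_A'$. This proves the last sentence of the theorem. It also allows us to choose $\bar v$ and $\chi$ separately for each of (1)--(4).

\textbf{Step 4: Places prime to $p$.} By Theorem \ref{thm:unitary}(2), the elements in \eqref{eq:TWrel}, formed with $\wt P'_v$ and $\wt P''_v$, lie in the kernel of $\wt t_N$. So they act as zero in $r_1$ and $r_2$. By the choice of $\xi$, the element $\wt P''_v(\phi_v)$ is invertible on the image of $\pr_i$ in $r_1$. Likewise $\wt P_v'(\phi_v)$ is invertible on the kernel of $\pr_i$ and on $r_2$. This proves (2). It also shows that $r_2$ is unramified along $(v_{i,N})$, so that $\rho_A$ is unramified along $(v_{i,N}^c)$.

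For any other sequence $u_N\notin S\cup Q_N$, choose $\chi_N$ so that $u_N$ is good, and apply Theorem \ref{thm:unitary}(1). This proves (1). If $v_0\nmid p$, then $\wt P_{v_0}(\phi_{v_0})$ lies in the kernel of $\wt t_N$. The last two factors of \eqref{eq:satake} are invertible on $r_1$, and (4) follows.

\textbf{Step 5: Places above $p$.} Let $v\mid\bar v$ and $g'=(g'_N)\in\bGa$. Let $\Lambda_N$ be the $B_N$-module spanned by the right translates of the function $g\mapsto\wt t_N(g'_Ng)$ on $\GFv$. It is a lattice in a subquotient of a sum of representations $r(\pi)$. By Theorem \ref{thm:unitary}(3), it is semistable over a fixed extension of $F_v$, with weights in a fixed interval.

Let $\Lambda$ be spanned, over the image of $\prod_NB_N$ in $A^\circ$, by the right translates of $g\mapsto\bt_\chi(g'g)$. Recall that $\bt_\chi$ is the trace of a limit representation. Hence, for each $j$ and most $N$, the map $x_{N,j}$ carries $\Lambda_N$ onto the image of $\Lambda$ in the $A^\circ/p^j$-valued functions. These quotients of $\Lambda$ are cofinal, so $\Lambda[1/p]$ is potentially semistable by Lemma \ref{lem:Liu}. If $v=v_0$, the second part of that lemma shows that $\wt P_{v_0}(\Phi)$ vanishes on its $D_{\mathrm{st}}$.

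As $g'$ varies, the $A$-span of these modules contains all matrix coefficients of $r_1|_{\GFv}$. So $r_1|_{\GFv}$ embeds $A$-linearly in a power of this span. As $\chi|_{\GFv}$ is crystalline, we obtain (3), and (4) follows as before.
\end{proof}

\subsection{The structure of the patched complex}
Assume now that the Taylor--Wiles datum is full. Call a quotient $R$ of $\bbT_\infty$ \emph{Galois} if it is an inverse limit of rings $A$ as in Theorem \ref{thm:galois}. It then carries a representation $\rho_R$.

Let $I\subset\Sinf$ be an ideal, let $q$ be accessible, and put
\[
\cQ^q(I)=\coker\big(H^q(C)\to H^q(C\otimes\Sinf/I)\big).
\]
By the Mittag-Leffler condition, this is the inverse limit of the cokernels attached to the maps $\Sinf/\m^k\to\Sinf/(I+\m^k)$. Applying Theorem \ref{thm:galois} to finite sums of these maps, we see that $\bbT_\infty$ acts on $\cQ^q(I)$ through a Galois quotient.

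Let $R$ be a Galois quotient, and let $R'\subset R$ be the closed subalgebra generated by the traces of $\rho_R$. It contains the image of $\Sinf$ by Theorem \ref{thm:galois}(2). So $R'$ is finite over $\Sinf$, and $\dim R'=\dim R$. As $\rho$ is absolutely irreducible, $\rho_R$ descends to $R'$, retaining properties (1)--(3).

A tangent vector of $R'$ thus gives a limit cocycle $\beta\colon\bGa\to\ad\rho$, whose class determines it. It also gives a tangent vector $t=(t_i)\in E^r$ of $\Sinf$.

\begin{lemma}\label{lem:reciprocity}
\begin{enumerate}
\item For every $z\in H^1(\GFS,\ad\rho(1))$ we have
\[
\sum_{v\in S}\langle\beta_v,z_v\rangle=\pm\sum_it_i\ev_i(z),
\]
where $\langle\cdot,\cdot\rangle$ is the local Tate pairing.
\item Let $R^{\mathrm{loc}}=\widehat\bigotimes_{v\in S}R_v$ and $s=n^2|S|$. There is a surjection
\[
R^{\mathrm{loc}}[[X_1,\dots,X_g]]\to R'[[Y_1,\dots,Y_s]]
\]
whose source has dimension $r-l_0+s$. In particular $\dim R\leq r-l_0$.
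\end{enumerate}
\end{lemma}
\begin{proof}
(1) Scale $\beta$ and $z$ to be integral. Modulo $p^j$, the cocycle $\beta$ is an ultraproduct of continuous cocycles $\beta_N$. For most $N$ these are unramified outside $S\cup Q_N$, since otherwise a sequence of offending places would contradict Theorem \ref{thm:galois}(1). The local invariants of $\beta_N\cup z$ sum to zero. At $v=v_{i,N}$ the class $z$ is unramified, so the invariant is $\tr(\beta_N(\gamma)z(\phi_v))$ up to a universal sign, where $\gamma\in I_v$ has $\langle\gamma\rangle=1+y_i$. By Theorem \ref{thm:galois}(2), $\beta_N(\gamma)$ tends to $t_i\pr_{\alpha_i}$. Now pass to the limit.

(2) For each $v\in S$, conjugate $\rho_{R'}|_{\GFv}$ by a universal matrix congruent to $1$. This defines a map $R^{\mathrm{loc}}\to R'[[Y_1,\dots,Y_s]]$. Its relative tangent space has dimension $g'+\sum_{v\in S}h^0(\GFv,\ad\rho)$, where $g'$ is the dimension of the space of tangent vectors of $R'$ which are locally trivial at $S$.

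For such a vector, (1) shows that $t$ lies in a subspace of $E^r$ of codimension $h^1(\GFS,\ad\rho(1))$, because the datum is full. If $t=0$, the $\beta_N$ are cocycles of $\GFS$. There are only finitely many of these modulo $p^j$, so $\beta$ comes from a locally trivial class in $H^1(\GFS,\ad\rho)$. Let $g''$ be the dimension of the space of such classes. The global Euler characteristic formula and Poitou--Tate duality give
\[
h^1(\GFS,\ad\rho(1))=fn^2+g''+\sum_{v\in S}h^0(\GFv,\ad\rho)-1.
\]
So the relative tangent space has dimension at most $g=r-fn^2+1$. Finally, $\dim R^{\mathrm{loc}}=s+fn(n-1)$.
\end{proof}

\begin{proposition}\label{prop:koszul}
We have $\bbT_\infty=\Sinf/I$, where $I$ is generated by a regular sequence of length $l_0$. The complex $C$ is a sum of $\dim(\Pi^\infty)^K$ copies of the Koszul complex of this sequence. The ring $\bbT_\infty$ is itself Galois.
\end{proposition}
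\begin{proof}
A central unit $u\in\O_F^\times\cap K$ acts trivially on cohomology, and hence also on $V_\lambda$. It acts on the coefficients through $\prod_i(1+y_i)^{-m_i\log_iu}$, where $\log_i u$ is the limit of its logarithms at the $v_{i,N}$. Up to sign, $m_i\log_iu$ is the value of $\ev_i$ on the Kummer class of $u$ times the identity matrix. Since the datum is full, the units give $f-1$ elements of $\m$ which have independent linear terms and annihilate $H^*(C)$.

Let $\q$ be a minimal prime of the support of $H^*(C)$. Its height $k$ is thus at least $f-1$. Let $C'$ be a minimal model of $C_\q$, and let $q_1$ be its lowest degree. As $C'$ has cohomology of finite length, the acyclicity lemma gives $H^q(C')=0$ for $q<q_1+k$. Moreover $C'^q\neq0$ for $q_1\leq q<q_1+k$, since otherwise $C'$ would have a non-zero summand which is both exact and minimal.

One of these $k$ consecutive degrees $q$ is accessible. Indeed $k\geq1$, and $k\geq n$ in case (a) of (H). For this degree, $\cQ^q(\q)_\q=C'^q/\q C'^q$ is non-zero. Hence some Galois quotient has dimension at least $r-k$, and Lemma \ref{lem:reciprocity}(2) gives $k\geq l_0$. Since $C$ lies in degrees $[q_0,q_0+l_0]$, it follows from \cite[Lem.~6.2]{CG} that $C$ is a resolution of its top cohomology.

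The $\Sinf$-algebra of derived endomorphisms of $C$ generated by $\mathcal H_S$ is finite. It surjects onto $\End((\Pi^\infty)^K)$, with kernel in its radical. Lifting matrix units, we write $C$ as a sum of copies of a complex $C_1$ with ranks $\binom{l_0}{i}$. The top cohomology of $C_1$ is $\Sinf/I$, where $I$ has $l_0$ generators and height at least $l_0$. So the generators form a regular sequence, and $C_1$, being a minimal resolution, is their Koszul complex.

The algebra $\bbT_\infty$ commutes with the matrix units, so it equals $\End(\Sinf/I)=\Sinf/I$. As $l_0\geq n$, there is an accessible $q$ in $[q_0,q_0+l_0)$. For this $q$, the module $\cQ^q(I)=C^q/IC^q$ is free and non-zero over $\bbT_\infty$. Hence $\bbT_\infty$ is Galois.
\end{proof}

In particular, Lemma \ref{lem:reciprocity} applies with $R=R'=\bbT_\infty$.

\subsection{Genericity}\label{ssec:generic}
\begin{lemma}\label{lem:branch}
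Let $v_0$ be a split place such that $\Pi_{v_0}$ and $\Pi_{v_0^c}$ have Iwahori-fixed vectors. Then $\cX_n$ has a maximal branch at $W=\WD(\rho|_{\Gamma_{F_{v_0}}})$ of embedding dimension at most $n^2+l_0$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:lgc0}, $W$ is a point of $\cX_n$. Extend scalars to $\Qp$ and complete. After adjoining variables which change the basis of the universal Weil--Deligne representation, $R_{v_0}$ becomes a power series ring over $\widehat\O_{\cX_n,W}$. For $v_0\mid p$, this is \cite[Lem.~3.2.1, Prop.~3.3.1]{Kis08}.

Let $T$ be the quotient of $\bbT_\infty$ by a minimal prime. It has dimension $r-l_0$ and embedding dimension at most $r$. Lemma \ref{lem:reciprocity}(2) gives a surjection from a ring of the form $\widehat\O_{\cX_n,W}\widehat\otimes R''$ onto a power series ring over $T$ of the same dimension. The target is therefore an irreducible component of the source. That is, it is the product of a branch $Z$ and a component of $R''$. Embedding codimension is non-negative and additive in products, so that of $Z$ is at most $l_0$.

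It remains to show that $Z$ is maximal. Let $\Omega$ be an algebraic closure of the fraction field of $T$. Over $\Omega$, the Weil--Deligne representation of $\rho_T$ has the form $W_\Omega=\bigoplus_j\Sp_{n_j}(b_j)$. It is conjugate to the representation at the generic point of $Z$, so it is generic and has distinct Frobenius eigenvalues. By Theorem \ref{thm:galois}(4), its characteristic polynomial is therefore $P_{v_0}$. The $b_j$ are integral over $T$, and $\overline W_\Omega=\bigoplus_j\Sp_{n_j}(\bar b_j)$ is obtained by reducing them.

Cut the top cohomology of $C$ by a lift of a rank one idempotent at the places of $S\setminus\{v_0\}$, and tensor with $T$. We obtain a free $T$-module which deforms $\Pi_{v_0}^{\mathrm{Iw}}$ as a module over the Iwahori--Hecke algebra. The centre acts on it through $P_{v_0}$. An irreducible Iwahori-spherical representation of $\GL_n$ is generic if and only if it contains the sign character of the finite Hecke algebra \cite{BM}. The sign character persists under deformation, so over $\Omega$ our module has a generic constituent. Its parameter must be $W_\Omega$. Comparing dimensions gives
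\[
n!\Big/\prod_jn_j!\leq\dim\Pi_{v_0}^{\mathrm{Iw}}.
\]
The left side is also the dimension of the Iwahori invariants in the product of Steinberg representations attached to $\overline W_\Omega$. The generic constituent of that product is $\Pi_{v_0}$, since the cuspidal supports agree. So the product is irreducible, and $\overline W_\Omega=\rec^T(\Pi_{v_0})$ is generic.
\end{proof}

We now drop (H) and use base change. The image of $\rho\oplus\epsilon$ is a compact $p$-adic Lie group, so its Frattini subgroup is open. The image is therefore unchanged over any finite extension of $F$ which is linearly disjoint from a certain fixed one. We can find solvable CM extensions of this kind with prescribed behaviour at finitely many places \cite[Lem.~4.1.2]{CHT}. Over them, our irreducibility hypothesis persists and the base change of $\Pi$ \cite{ArCl} is cuspidal.

\begin{proposition}\label{prop:generic}
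For every finite place $v_0$, the representation $W=\WD(\rho|_{\Gamma_{F_{v_0}}})$ is generic.
\end{proposition}
\begin{proof}
Genericity may be checked over a finite extension. Let $\ell_0$ be the prime below $v_0$. After base change, we may assume that condition (b) of (H) holds, that $v_0$ is as in Lemma \ref{lem:branch}, and that $F$ contains an imaginary quadratic field $F_1$ in which $\ell_0$ is inert.

Let $k$ be a large prime, and let $L^+/\Q$ be cyclic of degree $k$ with $\ell_0$ split completely. Let $\eta_0$ be an algebraic Hecke character of $F_1L^+$ of weight zero which is unramified above $\ell_0$. We choose it so that its $k$ exponents above one embedding of $F_1$ are far apart. The character $\eta_0/\eta_0^c$ has trivial local components above $\ell_0$, because $c$ fixes these places. Let $\eta$ be its pullback to $L=FL^+$.

By \cite{ArCl}, the representation $\rho'=\rho\otimes\Ind_{\Gamma_L}^{\Gamma}\eta$ is attached to a cuspidal representation $\Pi'$ of $\GL_{nk}(\mathbb A_F)$. It is regular algebraic by the choice of exponents, and Iwahori-spherical at $v_0$ and $v_0^c$. The Weil--Deligne representation of $\rho'$ at $v_0$ is $W^{\oplus k}$.

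We check that $\rho'|_{\Gamma_{F_\infty}}$ is absolutely irreducible. As $k$ is large, $[LF_\infty:F_\infty]=k$ and $\rho$ is irreducible over $LF_\infty$. Suppose that $\rho\eta\cong\rho\eta^g$ over $LF_\infty$ for some $g\neq1$. Then $(\eta^g/\eta)^n$ factors through the cyclotomic extension, so all its Hodge--Tate weights are equal. This is false, since they are non-zero and opposite at conjugate embeddings. Mackey's criterion now applies.

Thus Lemma \ref{lem:branch} holds for $\Pi'$, whose defect is $fnk-1$. If $W$ were not generic, Proposition \ref{prop:singular} would give
\[
k(k-1)(n^2+1)\leq k^2n^2+fnk-1.
\]
This fails once $k\geq n^2+fn+1$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume first that (H) holds, and fix a full Taylor--Wiles datum. Consider the two maps
\[
E^r\to(I/\m I)^\vee,\qquad E^r\to V_\Pi^\vee,
\]
which send $t$ to the derivative along $t$ and to $\sum_it_i\ev_i$. The kernel of the first is the tangent space of $\bbT_\infty$, and has codimension at most $l_0$. The second is surjective because the datum is full.

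By Proposition \ref{prop:generic}, the cocycle attached to a tangent vector of $\bbT_\infty$ lies in $H^1_f$ at every $v\in S$. It is therefore locally orthogonal to $V_\Pi$. By Lemma \ref{lem:reciprocity}(1), the first kernel is contained in the second. Hence $\dim V_\Pi\leq l_0$, and \eqref{eq:GW} gives $H^1_f(F,\ad\rho)=0$ and $\dim V_\Pi=l_0$. The two kernels then coincide, and we obtain an isomorphism
\begin{equation}\label{eq:conormal}
I/\m I\cong V_\Pi.
\end{equation}
For general $F$, the group $H^1_f(F,\ad\rho)$ injects into the same group over a solvable extension satisfying (H). Together with Proposition \ref{prop:derived}, this proves (1).

By Proposition \ref{prop:koszul}, the space $C\otimes E$ is a sum of copies of $\bigwedge(I/\m I)^\vee$. By Proposition \ref{prop:C}(2), the operator $\sum_it_i\partial_{\bv_i}$ acts on it as exterior multiplication by the image of $t$. In view of \eqref{eq:conormal}, there is thus a unique linear map $w\mapsto\partial_w$ with $\partial_{\bv_i}=\partial_{\ev_i}$ for all $i$. It makes $\mathscr H^*$ free of rank one over $\bigwedge V_\Pi^\vee$.

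We show that this map is independent of all choices, by taking unions of data as in \cite{Ven}. It does not change when a full datum is enlarged. Given two full data, Proposition \ref{prop:TW} provides a third which can be joined to either of them. So the map is independent of the datum. Any single Taylor--Wiles sequence belongs to a full datum, so the formula $\partial_\bv=\partial_{\ev_{h,\alpha}}$ holds for every $\bv$, for our fixed $\cF$.

The trace map is inverse to the identification in Lemma \ref{lem:e}(1). So, up to a fixed power of $p$, the operator $\partial_\bv$ is the $\cF$-limit of endomorphisms of the finite groups $H^*(X_K,V_\lambda^\circ/p^j)$, and these endomorphisms do not depend on $\cF$. By a diagonal argument, the limit along any other non-principal ultrafilter is an ordinary limit along a subsequence. That subsequence is again a Taylor--Wiles sequence of type $(h,\alpha)$, and its limit can be computed with $\cF$. This proves (2).

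Dualising the isomorphism $\bigwedge V_\Pi^\vee\otimes\mathscr H^{q_0}\cong\mathscr H^*$ gives
\[
H_*(X_K,V_\lambda\otimes\sigma)_\Pi\cong\bigwedge V_\Pi\otimes H_{q_0}(X_K,V_\lambda\otimes\sigma)_\Pi,
\]
under which $\partial_w^t$ is contraction with $w$. Exterior multiplication is then a free action satisfying the relation in (3). For two such actions, the difference of the operators attached to $z$ anticommutes with all $\partial_w^t$ and vanishes in the top degree. It is therefore zero, since the top degree generates the homology under the $\partial_w^t$.

The action comes from the dual of $\mathscr H^*$, so it commutes with Hecke operators and with change of level. Changing the generator of $\Z_p(1)$ scales $\ev_{h,\alpha}$ and $\partial_\bv$ by the same factor, and so does not affect it. By Proposition \ref{prop:derived}, $\Rss$ is the algebra $\bigwedge V_\Pi$ with zero differential. Since a complex of vector spaces is equivalent to its homology, the action lifts to the chain complex.

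Finally, the dual of $C$ is a Koszul resolution of a free $\bbT_\infty$-module. The algebra $\Tor_*^{\Sinf}(\bbT_\infty,E)=\bigwedge(I/\m I)$ acts on its reduction by exterior multiplication. Under \eqref{eq:conormal}, this is the action just defined.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
If $\Pi$ has a supercuspidal component, then $\rho$ is absolutely irreducible by Theorem \ref{thm:lgc0}. If $n=2$ and $\rho$ is reducible, its constituents are de Rham characters. They then come from Hecke characters, which contradicts the cuspidality of $\Pi$. So $\rho$ is absolutely irreducible in both cases.

Suppose that it becomes reducible over $F_\infty$. Then $\End_{\Gamma_{F_\infty}}(\rho)$ contains a non-trivial character $\eta$ of the abelian group $\Gamma/\Gamma_{F_\infty}$, and $\rho\cong\rho\otimes\eta$. We have $\eta^n=1$, and $\Pi\cong\Pi\otimes\eta$ by strong multiplicity one. This was excluded, so Theorem \ref{thm:main} applies.
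\end{proof}

\end{document}
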